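\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\PP{\mathbb P}\def\FF{\mathbb F}
\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cM{\mathcal M}
\def\e{\varepsilon}\def\om{\omega}\def\th{\theta}
\def\Im{{\rm Im}\,}\def\Re{{\rm Re}\,}

\title[The Birkhoff Conjecture for algebraic billiards]{On the Birkhoff Conjecture for algebraic billiards on arbitrary annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A strong form of the Birkhoff conjecture asks whether integrability on a single
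annulus, placed anywhere in the phase space, forces a convex billiard table to be
a conic. We prove this for all tables with algebraic boundary, in the plane, on
the sphere and in the hyperbolic plane, and for outer billiards. The table need
not be symmetric, generic or close to a conic. The annulus may be arbitrarily
thin, and it may lie in an island, provided its rotation number is not constant.
The proof continues the action-angle coordinates to all complex values of the
angle, and deduces that the first integral is algebraic. As applications, for
every algebraic oval other than a conic, Mather's $\beta$-function has a dense set
of corners, and no elliptic periodic orbit with non-linear Birkhoff normal form
can be normalized analytically.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be an {\it oval}, that is, a real-analytic simple closed curve of
positive geodesic curvature in the Euclidean plane, the round sphere or the
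hyperbolic plane. An oriented geodesic crossing the convex domain bounded by
$\Gamma$ is reflected at the point where it leaves the domain. This defines the
{\it billiard map}. A plane oval also defines an {\it outer billiard map}: from an
exterior point one draws the right tangent to $\Gamma$, and reflects the point
through the point of contact. In all four cases we obtain an analytic exact
area-preserving twist map $T$ of an open cylinder $\cM$; see \cite{Bialy2,Tab}.

In the usual models of these surfaces in $\R^3$, geodesics are sections by planes
through the origin. We call $\Gamma$ {\it algebraic} if a non-zero homogeneous
polynomial vanishes on it, and a {\it conic} if the polynomial can be taken of
degree two. Algebraic ovals are $C^\infty$-dense among all ovals.

\subsection{Integrable billiards and Birkhoff conjecture}
Billiards in conics are integrable. The conjecture that there are no other
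examples goes back to Birkhoff and Poritsky \cite{Po}; for outer billiards see
Tabachnikov \cite{Tab2}. Its content depends on where integrability is required,
and the known results fall into four groups.

\begin{itemize}
\item[-] {\it Large regions.} Bialy \cite{Bialy,Bialy2} showed that only circles have
the whole cylinder foliated by non-contractible invariant curves. Bialy and Mironov
\cite{BM2} treated centrally symmetric plane tables foliated up to rotation
number $1/4$.
\item[-] {\it Tables close to an ellipse.} Local rigidity was proved by Avila, De Simoi
and Kaloshin \cite{ADK} for small eccentricity, and by Kaloshin and Sorrentino
\cite{KS} in general. Koval \cite{Koval} needs only caustics near the boundary, for
almost every ellipse. Huang \cite{Huang} needs only an arbitrary interval of
rotation numbers, for every non-circular ellipse.
\item[-] {\it Polynomial integrals.} Here the problem was solved in constant curvature
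by the work of Bolotin \cite{Bol}, Bialy and Mironov \cite{BM1} and Glutsyuk
\cite{Gl}, and for outer billiards by Glutsyuk and Shustin \cite{GS}. In this
setting the table and the integral are both algebraic.
\item[-] {\it A neighborhood of the boundary.} The preprints \cite{OA1,OA2} show that
a smooth Euclidean table foliated by invariant curves near the boundary is an
ellipse.
\end{itemize}

None of these results answers the following question far from the ellipses.

\medskip
\noindent{\bf Question.} {\it Suppose that $T$ is integrable on some annulus in
$\cM$. Is $\Gamma$ a conic?}
\medskip

We use two notions of integrability. Throughout, $\T=\R/\Z$.

\begin{definition}\label{def}
{\rm (i)} $T$ is {\rm rationally integrable on an interval} if every rational number in
some non-empty open interval is the rotation number of a non-contractible invariant
curve made of periodic points.

{\rm (ii)} An {\rm integrable annulus} of period $m\ge1$ is a real-analytic embedding
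$P:\T\times J\to\cM$, where $J$ is an open interval, such that
\[
T^mP(\th,\om)=P(\th+\om,\om).
\]
\end{definition}

Condition (i) is the hypothesis of \cite{Huang}, except that the invariant curves
need not come from convex caustics. In (ii) the annulus may be contractible in
$\cM$. By the action-angle theorem, (ii) holds as soon as an iterate of $T$
preserves an analytic family of closed curves filling an annulus, with
non-constant rotation number.

\begin{maintheorem}
Let $\Gamma$ be an algebraic oval, and let $T$ be its billiard map in the plane, on
the sphere or in the hyperbolic plane, or its outer billiard map. If $T$ is
rationally integrable on an interval, or has an integrable annulus, then $\Gamma$
is a conic.
\end{maintheorem}

\begin{remark}
Nothing is assumed about the degree of $\Gamma$, its complex singularities, or its
position with respect to the isotropic directions. Compared with the theorems on
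polynomial integrals, we keep the algebraicity of the table, but the integral is
neither algebraic nor globally defined a priori.
\end{remark}

\begin{remark}
This is not a complete answer to the Question: transcendental tables are not
treated. The main obstacle is part (b) of the proof of Proposition \ref{extension},
where we use that a complexified curve of periodic orbits is compact. Islands on
which an iterate of $T$ is a rigid rotation, as proposed by Treschev \cite{Tre}, are
not covered either.
\end{remark}

\subsection{Applications}
Mather's $\beta$-function assigns to each rotation number the minimal average
action of orbits with that rotation number \cite{MF}. For inner billiards it is
equivalent to the maximal marked length spectrum.

\begin{corollary}\label{cor1}
If an algebraic oval is not a conic, then the rationals at which its
$\beta$-function is not differentiable are dense. In particular, an algebraic oval
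whose $\beta$-function agrees with that of a conic on some interval is a conic.
\end{corollary}

\begin{corollary}\label{cor2}
Let $\Gamma$ be an algebraic oval which is not a conic. Consider any non-resonant
elliptic periodic point whose Birkhoff normal form is not linear. Then no
real-analytic change of coordinates brings the return map to this normal form.
\end{corollary}

\begin{proof}[Proof of the corollaries]
By \cite{Mather}, $\beta$ is differentiable at $p/q$ exactly when there is an
invariant curve of periodic points with rotation number $p/q$. This gives
Corollary \ref{cor1}. In Corollary \ref{cor2}, an analytic normalization would
produce an integrable annulus around the periodic point.
\end{proof}

\subsection{Organization of the article}
Section \ref{secsetting} introduces a common model for the four billiards, and
Section \ref{secoutline} outlines the proof. Its four steps occupy Sections
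\ref{secends}--\ref{secpoles} and are assembled in Section \ref{secproof}.
Appendix \ref{app} shows that condition (i) of Definition \ref{def} implies
condition (ii).

\section{Notation and setting}\label{secsetting}

\subsection{One model for four billiards}
We use the dual description of billiards, as in \cite{Bol,BM1,Gl}. On the surface
of curvature $\kappa\in\{1,0,-1\}$, an oriented geodesic is a linear form
$P=(P^0,P^1,P^2)$ on $\R^3$, normalized by
\[
Q(P):=\kappa (P^0)^2+(P^1)^2+(P^2)^2=1 .
\]
The associated bilinear form $B$ gives the cosine of the angle between two
geodesics. Let $e(x)$ be the oriented geodesic tangent to $\Gamma$ at the point with
parameter $x$. The geodesics through this point are those lying in the plane
$\Pi_x={\rm span}(e(x),e'(x))$.

For outer billiards we put $Q(P)=(P^0)^2$, identify the plane with $\{P^0=1\}$, and
let $e(x)$ parametrize $\Gamma$ itself. Then $\Pi_x$ represents the tangent line.

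In all cases $Q(e)=1$, and the reflection at $x$ is
\begin{equation}\label{refl}
P\longmapsto 2B(P,e(x))\,e(x)-P,\qquad P\in\Pi_x .
\end{equation}
Since the curvature is positive, $\det(e,e',e'')\neq0$. We choose the parameter
$x\in\T$, and rescale the volume form by a constant, so that
\[
\det(e,e',e'')=1 .
\]
This is the {\it Lazutkin parameter}. The invariant area form on $\{Q=1\}$ is
$\eta_P(v,w)=\det(P,v,w)$.

\subsection{Coordinates near the boundary}
Put $H=Q(e')$. Differentiating the two normalizations, we get
\begin{equation}\label{ode}
e'''=A_1e'+A_0e,\qquad A_0=B(e,e''')=-\tfrac32H'.
\end{equation}
A point of $\cM$ close to the curve $e$, and its image, can be written as
\begin{equation}\label{xt}
P=Ce(x)-te'(x),\qquad TP=Ce(x)+te'(x),\qquad C=\sqrt{1-H(x)t^2},
\end{equation}
and then $\eta=(t/C)\,dt\wedge dx$. The coordinates $(x_1,t_1)$ of $TP$ solve
$Ce(x)+te'(x)=C_1e(x_1)-t_1e'(x_1)$. Expand this equation in the basis
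$e(x),e'(x),e''(x)$, and divide the last component by $x_1-x$. The implicit function
theorem shows that $T$ extends analytically across $t=0$:
\begin{equation}\label{laz}
x_1=x+2t+\sum_{n\ge2}\phi_n(x)t^n,\qquad t_1=t+\sum_{n\ge3}\psi_n(x)t^n .
\end{equation}
There is no $t^2$ term in $t_1$ because $\eta$ is preserved. Give weight $2$ to $A_1$
and $H$, weight $3$ to $A_0$, and let each derivative add $1$. By scaling, $\phi_n$
and $\psi_n$ are polynomials of weight $n-1$ in these functions and their
derivatives.

An {\it integrable collar} is a real-analytic change of coordinates near
$\T\times\{0\}$,
\[
x=K(\th,\om)=\th+O(\om),\qquad t=t(\th,\om)=\om/2+O(\om^2),
\]
in which $T$ becomes $(\th,\om)\mapsto(\th+\om,\om)$. In this case we define
$P(\th,\om)$ by \eqref{xt} and put $m=1$. For annuli and collars alike, invariance
under irrational rotations gives $P^*\eta=c(\om)\,d\th\wedge d\om$. The function $c$
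has no zeros for an annulus, and has a simple zero at $\om=0$ for a collar.

\begin{lemma}\label{commute}
Let $\om_0\in\R$ and $k\ge1$. Let $\Psi$ be a holomorphic map into $\C/\Z\times\C$,
defined near $\{\Im\th=h\}\times\{\om_0\}$ and equal to the identity for $\om=\om_0$.
If $\Psi$ commutes with $(\th,\om)\mapsto(\th+k\om,\om)$, then
$\Psi(\th,\om)=(\th+b(\om),\om)$.
\end{lemma}

\begin{proof}
Write $\Psi=(\th+\Psi_1,\Psi_2)$. Then $\Psi_2(\th+k\om,\om)=\Psi_2(\th,\om)$ and
$\Psi_1(\th+k\om,\om)-\Psi_1(\th,\om)=k(\Psi_2-\om)$. Compare Fourier coefficients
for real irrational $\om$.
\end{proof}

\subsection{Complexification}
From now on $\Gamma$ is algebraic. The projectivization of $e$ lies on an
irreducible curve $\cC\subset\C\PP^2$, which is a conic if and only if $\Gamma$ is.
Let $\Sigma$ be the normalization of $\cC$. Let $d$ be its class, that is, the number
of tangents through a generic point. Unless $\cC$ is a conic, $d\ge3$.

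The orders of contact of lines with the branch of $\cC$ at $\sigma\in\Sigma$ form the
{\it vanishing sequence} $(0,a_1,a_2)$ of $\sigma$. We call $\sigma$ {\it ordinary}
if this sequence is $(0,1,2)$. If $\Sigma$ has genus $g$, the Pl\"ucker formula
\cite[Ch.~I]{ACGH} reads
\begin{equation}\label{plucker}
\sum_{\sigma\in\Sigma}(a_1+a_2-3)=3(\deg\cC+2g-2).
\end{equation}

If $Q$ does not vanish at $\sigma$, then \eqref{refl} defines a projective involution
of the tangent line at $\sigma$. Let $P$ be a point of this line. We call the
reflection of $P$ at $\sigma$ {\it regular} if moreover $\sigma$ is ordinary and $P$
is not the point of contact. A regular reflection extends to a local biholomorphism
of $\C\PP^2$ near $P$, by the implicit function theorem. All reflections of real
orbits in $\cM$ are regular.

We write $P_j$ for the image of $T^jP$ in $\C\PP^2$. The $P_j$ are analytic and
algebraic functions on the connected manifold $\cM$. The $j$-th point of contact, as
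a point of $\Sigma$, is a rational function of $(P_j,P_{j+1})$. On an integrable
annulus or collar,
\begin{equation}\label{shift}
P_{j+m}(\th,\om)=P_j(\th+\om,\om).
\end{equation}

\section{Outline of the proof}\label{secoutline}

For an ellipse, the invariant curves are parametrized by elliptic functions of the
angle, and their complex singularities are the main tool of \cite{KS}. We show that
every integrable annulus of an algebraic billiard has a similar structure.

\smallskip
\noindent{\bf Step 1} ({\it Reconstruction}). The complexified billiard is
multivalued. Nevertheless, the middle of a long orbit segment is a rational
function of its ends (Proposition \ref{ends}).

\smallskip
\noindent{\bf Step 2} ({\it Complex extension}). Fix a rational $\om_0$, and consider
the largest strip of angles on which the $P_j$ are meromorphic. One point of its
boundary can be crossed, by using non-real values of $\om$. Nearby irrational
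rotations bring every other boundary point close to this one, in the past and in
the future. Step 1 then removes all singularities (Proposition \ref{extension}).

\smallskip
\noindent{\bf Step 3} ({\it Algebraic integral}). It follows that the invariant curves
are algebraic of bounded degree. This gives a global first integral, which carries
integrability to the boundary (Proposition \ref{collar}).

\smallskip
\noindent{\bf Step 4} ({\it Singularities}). By Step 2, applied at the boundary, $e(x)$
is meromorphic on $\C$. We classify its poles and conclude by \eqref{plucker}
(Proposition \ref{conic}).

\smallskip
The plan of recovering an orbit from its ends in order to widen a strip of
meromorphy, and then studying the poles, appears in \cite{OA1} for Euclidean tables
near the boundary. The group theory in Step 1 follows Tutte \cite{Tutte} and Burger
and Mozes \cite{BuMo}. Monomial models of local branches and Pl\"ucker formulas are
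used in \cite{Gl,GS}. We do not rely on the results of these papers.

\section{Reconstruction of an orbit from its ends}\label{secends}

An {\it $n$-arc} in a graph is a path with $n$ edges and no backtracking.

\begin{lemma}\label{group}
Let $G$ be a vertex-transitive group of automorphisms of a connected $d$-regular
graph $\cG$, with $d\ge3$. Suppose that the stabilizer of a vertex induces the full
symmetric group on its neighbors. Then either $\cG$ is a tree, or vertex stabilizers
are finite.
\end{lemma}

\begin{proof}
Consider the statement $(A_n)$: $G$ is transitive on $n$-arcs, and the stabilizer of
an $n$-arc induces $S_{d-1}$ on its forward extensions. The hypothesis gives $(A_1)$.

Assume $(A_n)$. Then $G$ is transitive on $(n+1)$-arcs. The stabilizer of an $n$-arc
acts on its backward and forward extensions through a subgroup
$W\subset S_{d-1}\times S_{d-1}$, which projects onto both factors. The intersections
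$N_-$, $N_+$ of $W$ with the two factors are normal subgroups of $S_{d-1}$ of the same
order.

If they are non-trivial, then $N_-$ is transitive, being a non-trivial normal
subgroup of a primitive group. Any element of $W$ can then be corrected by an element
of $N_-$ so as to fix a given backward extension. This proves $(A_{n+1})$.

If they are trivial, then an element fixing an $n$-arc and all its backward
extensions fixes all its forward extensions. So an element fixing a ball of radius $n$
pointwise fixes the concentric ball of radius $n+1$. Moving the center, we see that it
is the identity. Hence vertex stabilizers are finite.

Finally, suppose that $(A_n)$ holds for all $n$. If $\cG$ had a cycle of length $n$,
all $n$-arcs would be closed. This is impossible, since an $(n-1)$-arc has at least
two forward extensions.
\end{proof}

\begin{proposition}\label{ends}
Let $d\ge3$. There is $M\ge0$ such that, whenever $a<j<b$, the point $P_j$ is a
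rational function of $P_{a-M},\dots,P_a$ and $P_b$.
\end{proposition}

\begin{proof}
Let $\FF$ be an algebraic closure of the field generated by the affine coordinates of
all the $P_j$. It has transcendence degree $2$ over $\C$. Call a point of
$\PP^2(\FF)$ generic if its two affine coordinates are algebraically independent over
$\C$. A generic point lies on $d$ distinct tangents to $\cC$. Its $d$ reflections are
distinct, and they are generic because the original point is algebraic over each of
them. Join every generic point to its reflections, and let $\cG$ be the component of
$P_0$. It is a $d$-regular graph, in which $(P_j)$ is a path with no backtracking.

Any generic point is sent to any other by an element of ${\rm Aut}(\FF/\C)$. Hence
the field automorphisms preserving $\cG$ induce a vertex-transitive group $G$. The
monodromy group of a generic line section of an irreducible plane curve is the full
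symmetric group \cite[Ch.~III, \S1]{ACGH}. Applied to the dual of $\cC$, this shows
that Lemma \ref{group} applies. Recall also that an element of $\FF$ belongs to a
subfield containing $\C(P_a)$ as soon as it is fixed by all automorphisms over that
subfield.

If $\cG$ is a tree, an automorphism fixing $P_a$ and $P_b$ fixes $P_j$, and we take
$M=0$.

Otherwise, let $G_k$ be the pointwise stabilizer of $P_{-k},\dots,P_0$. These finite
groups decrease, so $G_M=G_{M+1}$ for some $M$. The shift $P_j\mapsto P_{j+1}$ is
induced by composition with $T$, hence by an element of $G$. So the stabilizer of
$P_{-M},\dots,P_1$ has order $|G_{M+1}|=|G_M|$, and therefore equals $G_M$. Thus $P_1$
is a rational function of $P_{-M},\dots,P_0$, and the claim follows by iteration.
\end{proof}

\section{Complex extension of action-angle coordinates}\label{secext}

We use the following classical theorem on the radius of meromorphy; see
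\cite{Levi,Siu}.

\medskip
\noindent{\bf Theorem (Hartogs--Levi).} {\it Let $U\subset\C$ be a domain, and let $f$
be meromorphic near $\{\th_*\}\times U$. Let $R(\om)$ be the supremum of the $r$ such
that $f$ extends meromorphically to a neighborhood of
$\{|\th-\th_*|<r\}\times\{\om\}$. Then $\log R$ is superharmonic on $U$, or
identically $+\infty$.}
\medskip

\begin{proposition}\label{extension}
Let $d\ge3$. Consider an integrable annulus and a rational $\om_0\in J$, or an
integrable collar and $\om_0=0$. Then every $P_j$ extends meromorphically to a
neighborhood of $\C/\Z\times\{\om_0\}$. Moreover, either the maps $P_j(\cdot,\om_0)$
have a common non-real period, or they are all rational functions of
$\zeta=e^{2\pi i\th}$.
\end{proposition}

\begin{proof}
Write $\om_0=p/q$, $n=mq$ and $\om=\om_0+s$, so that $T^n$ acts by
$\th\mapsto\th+qs$. For real $\om$, let $\rho(\om)$ be the supremum of the $h$ such
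that every $P_j$ extends meromorphically to a neighborhood of
$\{|\Im\th|<h\}\times\{\om\}$. By \eqref{shift} it suffices to test $m$ consecutive
indices, so $\rho$ is positive and lower semicontinuous. Put $\rho_0=\rho(\om_0)$.

\smallskip
{\it (a) A differential equation.} Let $f$ be an affine coordinate of $P_0$ which is
not constant on the circle $s=0$. In the case of an annulus this circle is an
algebraic curve, since it consists of fixed points of the algebraic map
$T^n\ne{\rm id}$. Along it,
\[
df\wedge d(f\circ T^n)=q\,f_\th^2\,d\th\wedge d\om=\frac{q}{c(\om_0)}\,f_\th^2\,\eta .
\]
Hence $f_\th$ is an algebraic function of $f$ on the circle. For a collar the same
follows from $\det(e,e',e'')=1$.

So $f_\th$ and the coordinates of $P_0,\dots,P_{n-1}$, restricted to $s=0$, generate
the function field of a compact Riemann surface $Z$. They define a non-constant
holomorphic map $\chi:\{|\Im\th|<\rho_0\}\to Z$. The meromorphic form
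$\nu=df/f_\th$ on $Z$ satisfies $\chi^*\nu=d\th$.

\smallskip
{\it (b) Crossing the boundary for $s=0$.} Suppose that $\rho_0<\infty$, and call the
circle $\Im\th=\rho_0$ the wall. Let $D\subset Z$ consist of the zeros and poles of
$\nu$, the points where $P_0:Z\to\C\PP^2$ is not an immersion, and the points where
one of the $n$ reflections is not regular. For a collar we replace the last kind by
the points where $\cC$ is not ordinary or $Q$ vanishes. The set $D$ is finite.

The cluster set of $\chi$ along the wall is non-empty and connected. It is not a
single point, since $\chi$ is not constant. So $\chi(\th_k)\to o\notin D$ for some
sequence $\th_k$ tending to a point $\th_*$ of the wall. A primitive of $\nu$ is a
coordinate near $o$, and in this coordinate $\chi$ is a translation. Hence $\chi$
extends holomorphically to a disc around $\th_*$, with values outside $D$.

\smallskip
{\it (c) Crossing it in both variables.} The $n$ regular reflections define a
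holomorphic map $F$ near $P_0(\th_*,\om_0)$, which fixes the curve $P_0(\cdot,\om_0)$
pointwise. For a collar, $F$ is the map \eqref{laz} in the variables $(x,t)$. Choose
local coordinates $(u,y)$ in which this curve is $\th\mapsto(\th,0)$. Near a generic
point $(\th,0)$ below the wall, our parametrization is a local biholomorphism
\[
\Phi(\th,s)=\big(\th+O(s),\ b(\th)s+O(s^2)\big),\qquad F\circ\Phi(\th,s)=\Phi(\th+qs,s).
\]
It follows that $\partial_y(u\circ F)=q/b$ on $y=0$, so $1/b$ is holomorphic near
$\th_*$. Moving $\th_*$ slightly along the wall and replacing $y$ by $y/b(u)$, we may
assume that $b=1$. Then
\begin{equation}\label{nearid}
F(u,y)=\big(u+qy+O(y^2),\ y+O(y^3)\big)
\end{equation}
below the wall, and hence on a whole neighborhood of $(\th_*,0)$.

Fix a small $r>0$. Choose $r'\in(r/2,r)$ so that $\Phi$ is holomorphic near
$S\times\{0\}$, where $S=\{\Im\th=\rho_0-r',\ |\Re(\th-\th_*)|\le2r\}$. Let $s$ be
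small with $|\arg s-\pi/2|<1/10$. Every $\th$ with $|\th-\th_*|<r/2$ equals
$\th'+kqs$, with $\th'$ within $q|s|$ of $S$ and $0\le k=O(1/|s|)$. By
\eqref{nearid}, during $k$ iterations $y$ changes by $O(s^2)$, and $u$ stays within
$O(s)$ of the segment $[\th',\th]$. Therefore
\[
\Phi(\th,s):=F^k\circ\Phi(\th',s)
\]
extends $\Phi$ holomorphically to these $(\th,s)$. The maps $P_{-M},\dots,P_0$ are
holomorphic functions of $(u,y)$, so they extend as well.

Apply the Hartogs--Levi theorem to their coordinates, with center $\th_*-ir/8$. On a
small circle $|s|=\e$ we have $R\ge r/8-o(1)$ everywhere, and $R\ge r/4$ on an arc of
fixed angle. The mean value inequality gives $R(\om_0)>r/8$. Thus there is $\delta>0$
such that $P_{-M},\dots,P_0$ are meromorphic on $V\times\{|s|<\delta\}$, where $V$ is
the open square with center $\th_*$ and side $2\delta$.

\smallskip
{\it (d) Nearby irrational rotations.} Let $\om$ be real, irrational, and so close to
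$\om_0$ that $|s|<\delta$ and $\rho(\om)>\rho_0-\delta$. We claim that
$\rho(\om)\ge\rho_0+\delta$.

Otherwise the circle $\Im\th=\rho(\om)$ meets $V$. Let $\th$ be any point of this
circle. There are integers $a<0<b$ with $\th+a\om$ and $\th+b\om$ in $V$, modulo $1$.
By \eqref{shift}, the maps $P_{ma-M},\dots,P_{ma}$ and $P_{mb}$ extend
meromorphically to a neighborhood of $(\th,\om)$. By Proposition \ref{ends}, so do
$P_0,\dots,P_{m-1}$. By complex conjugation the same holds on $\Im\th=-\rho(\om)$.
This contradicts the definition of $\rho(\om)$, and proves the claim.

\smallskip
{\it (e) Conclusion.} Apply the Hartogs--Levi theorem with center $\th-ih$, where $\th$
is any point of the wall and $0<h<\rho_0$. By (d), $R(\om)\ge h+\delta$ for all
irrational $\om$ near $\om_0$. These form a set which is non-thin at $\om_0$, being an
interval minus a countable set \cite[\S3.8]{Ran}. Hence $R(\om_0)\ge h+\delta$. This
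contradicts the definition of $\rho_0$, so $\rho_0=\infty$.

Now $\chi^*\nu=d\th$ holds on $\C$. So $\chi$ avoids the zeros and poles of $\nu$, and
it is a local isometry from $\C$ to their complement, endowed with the metric $|\nu|$.
Since $\C$ is complete, $\chi$ is a covering. Its deck group is a discrete group of
translations containing $\Z$. The cases of rank two and rank one give the two
alternatives of the statement.
\end{proof}

\section{An algebraic first integral}\label{secint}

In this section $d\ge3$, and $T$ has an integrable annulus of period $m$.

\begin{lemma}\label{algebraic}
There are $\om_0\in J$ and a non-empty open set of complex $\om$, accumulating at
$\om_0$, for which $P_0(\cdot,\om)$ parametrizes an algebraic curve.
\end{lemma}

\begin{proof}
{\it Case 1: for some rational $\om_0$ there is a non-real common period $\tau$.}
Take a horizontal circle close to $\T$ along which the maps $P_j(\th+\tau,\om)$,
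$0\le j\le m$, and their points of contact are holomorphic at $\om=\om_0$. There
$P_0$ is a local biholomorphism. So $P_0(\th+\tau,\om)=P_0\circ\Psi(\th,\om)$ for a
holomorphic map $\Psi$, equal to the identity for $\om=\om_0$. The reflections along
this circle are regular, so the same identity holds for $P_m$. By \eqref{shift},
$\Psi$ commutes with $(\th,\om)\mapsto(\th+\om,\om)$. Lemma \ref{commute} shows that
$\tau-b(\om)$ is a period of $P_0(\cdot,\om)$. Thus, for all $\om$ near $\om_0$, the
coordinates of $P_0(\cdot,\om)$ are elliptic functions, and they are algebraically
dependent.

\smallskip
{\it Case 2: for every rational $\om\in J$ the maps $P_j(\cdot,\om)$ are rational in
$\zeta$.} Their degrees might be unbounded, so we study the ends $\zeta=0,\infty$. For
each large prime $q$, choose $\om_q=p/q$ in lowest terms in a fixed compact subinterval
of $J$, and put $\lambda_q=e^{2\pi i\om_q}$. Let $f$ be an affine coordinate of $P_0$
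which is finite at both ends of all these curves, and set
\[
\Delta=f\circ T^m-f,\qquad \Lambda=(\Delta\circ T^m)/\Delta .
\]
For all but finitely many $q$, the function $\Delta$ does not vanish identically on
the circle $\om=\om_q$. It then has a zero at $\zeta=0$, of an order $k$ not divisible
by $q$. Hence $\Lambda$ tends to $\lambda_q^k$, a primitive $q$-th root of unity.

Let $Y$ be a smooth projective model of the field $\C(P_0,P_m,P_{2m})$ on which
$\Delta$ and $\Lambda$ are morphisms to $\PP^1$. Let $Y'$ be a smooth projective model
of $\C(P_0,P_m,P_{2m},P_{3m})$ on which the inclusion and the shift of the first field
define morphisms $\pi_0,\pi_1:Y'\to Y$. We regard $\Delta$ and $\Lambda$ as functions
on $Y'$ through $\pi_0$. The circle $\om=\om_q$ gives a curve $b_q:\PP^1\to Y'$ with
\[
\pi_1b_q(\zeta)=\pi_0b_q(\lambda_q\zeta).
\]
The points $b_q(0)$ lie on the curve $\{\Delta=0\}$, and $\Lambda$ takes distinct
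values at them. So, for large $q$, the point $o=b_q(0)$ lies on a component $E$ of this
curve which contains infinitely many of them, and $o$ avoids any prescribed finite
subset of $E$. On $E$ we have $\pi_0=\pi_1$, and $\Lambda$ is not constant. In
particular $\pi_0(E)$ is a curve. Fix a large $q$. We may assume that
$d(\Lambda|_E)\neq0$ at $o$, and that near $o$ each $\pi_i$ is a cyclic covering of
degree $n_i$, branched at most along $E$. Comparing orders of vanishing along $b_q$
gives $n_0=n_1$.

Extracting an $n_0$-th root, we find a local biholomorphism $\widetilde T$ of $(Y',o)$
with $\pi_0\circ\widetilde T=\pi_1$, equal to the identity on $E$. We choose the root so
that $\widetilde Tb_q(\zeta)=b_q(\lambda_q\zeta)$. Let $\mu$ be the multiplier of
$\widetilde T$ transverse to $E$. Since $\Delta\circ\widetilde T=\Lambda\Delta$, a
power of $\mu$ equals $\Lambda|_E$. So $d\mu\ne0$ at $o$.

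Let $u=0$ be a local equation of $E$. Put $F=\widetilde T^q$ and write
$u\circ F=u(1+v)$. The function $v$ vanishes on $b_q$ and equals $\mu^q-1$ on $E$.
Hence $(u,v)$ are coordinates at $o$, and $b_q$ parametrizes $\{v=0\}$.

Let $b(\zeta,s)\in Y'$ be the lift of our parametrization for $\om=\om_q+s$. By
Proposition \ref{extension}, it is holomorphic near $\{|\zeta|=r\}\times\{0\}$ for
generic small $r$. As $\pi_0$ is locally injective off $E$, we have
$Fb(\zeta,s)=b(e^{2\pi iqs}\zeta,s)$ there. Consequently
\begin{equation}\label{v}
v(b(\zeta,s))=2\pi iq\,\big(a+O(r)\big)s+O(s^2),
\end{equation}
where $a\ge1$ is the order of $u\circ b_q$ at $0$. The coefficient of $s$ is
holomorphic in $\zeta$, so $v\circ F-v=O(s^2)$. Thus $v\circ F-v$ vanishes to second
order on $\{v=0\}$. It also vanishes on $E$, so that
\[
F(u,v)=\big(u(1+v),\ v(1+O(uv))\big).
\]

Let $s$ be small with $\arg s$ close to $\pi/2$, and iterate $F$ starting from
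$b(\zeta,s)$. By \eqref{v}, initially $v$ is small and $\arg v$ is close to $\pi$. As
long as this holds, $|u_{k+1}|\le|u_k|(1-|v_k|/2)$, and so $\sum|u_kv_k|\le2|u_0|$. If
$r$ is small, $v_k/v_0$ therefore stays close to $1$, and the orbit remains in the chart
forever. By iteration, $b(\cdot,s)$ extends to a bounded holomorphic map of
$0<|\zeta|\le r$ into the chart. Hence it extends across $\zeta=0$.

The same argument with $F^{-1}$ applies at $\zeta=\infty$, for the same large $q$ and
the same $s$. In between, $P_0(\cdot,\om_q+s)$ is meromorphic by Proposition
\ref{extension}. So it is a rational function of $\zeta$, and we take $\om_0=\om_q$.
\end{proof}

\begin{proposition}\label{collar}
The map $T$ has an integrable collar.
\end{proposition}

\begin{proof}
The curve $P_0(\cdot,\om)$ lies on a curve of degree at most $N$ exactly when a
Wronskian in $\th$ vanishes identically. By Lemma \ref{algebraic} and the identity
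theorem, for some $N$ this holds for all $\om$ near $\om_0$. Take $N$ minimal. For
generic $\om$ we obtain an irreducible curve $C_\om$ of degree $N$.

For generic $(\th,\om)$ the points $P_{jm}$, $0\le j\le N^2$, are distinct and lie on
$C_\om$. By B\'ezout's theorem, no other curve of degree $N$ passes through them. By
Cramer's rule, the ratios of the coefficients of $C_\om$ are real rational functions of
these points. One of these ratios, $I$, is not constant, because the curves $C_\om$
fill an open set. Being a rational function of finitely many $P_j$, it is meromorphic on
$\cM$, and also across $t=0$ in the coordinates $(x,t)$. By analytic continuation,
$I\circ T^m=I$ everywhere.

Write $I=I_k(x)t^k+O(t^{k+1})$ with $I_k\not\equiv0$. By \eqref{laz}, invariance gives
$I_k'=0$. After subtracting a constant if necessary and rescaling, we may assume that
$k\ne0$ and $I_k=1$.

Suppose that a curve of zeros or poles of $I$, other than $\{t=0\}$, meets
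$\T\times\{0\}$. Take points on it with $t\to0$. For a fixed small $\e>0$, their first
$\e/|t|$ iterates under $T^m$ are again zeros or poles. By \eqref{laz}, these iterates
accumulate on a whole segment of $\{t=0\}$. This is impossible, since such curves meet
$\{t=0\}$ in a discrete set.

Hence $I^{1/k}=t+O(t^2)$ is an analytic first integral of $T^m$ near $\T\times\{0\}$.
On each of its level curves, $\eta/dI^{1/k}$ is an invariant $1$-form. Normalizing it
and integrating from $x=0$, we obtain an analytic angle $\th=x+O(t)$. In this angle
$T^m$ is the rotation by $m\om$, where $\om=2t+O(t^2)$ is a function of the integral.
Since $T$ commutes with $T^m$, Lemma \ref{commute} shows that $T$ is the rotation by
$\om$.
\end{proof}

\section{Singularities of the Lazutkin parametrization}\label{secpoles}

\begin{proposition}\label{conic}
An algebraic oval with an integrable collar is a conic.
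\end{proposition}

Suppose that it is not, so that $d\ge3$ and Proposition \ref{extension} applies. The
normalized vectors $e(\th)$ and $P(\th,\om)$ are then meromorphic on $\C$ and near
$\C\times\{0\}$, respectively. Indeed, if $\tilde e=we$ is a meromorphic multiple of $e$,
then $w^2=Q(\tilde e)$ and $w^3=\det(\tilde e,\tilde e',\tilde e'')$ are meromorphic,
hence so is $w$. For $P$ one uses $P^*\eta=c(\om)\,d\th\wedge d\om$ in the same way. Let
$X:\C\to\Sigma$ be the holomorphic map defined by $e$. Where $e$ is holomorphic,
$X(\th)$ is ordinary, because $\det(e,e',e'')=1$.

\subsection{The model at a pole}
Let $e$ have a pole, which we place at $\th=0$. In suitable linear coordinates on $\C^3$,
the components of $e$ are $\th^\alpha,\th^\beta,\th^\gamma$, each multiplied by
$1+O(\th)$. Here $\alpha<\beta<\gamma$ are integers and $\alpha<0$. The constant
Wronskian gives $\alpha+\beta+\gamma=3$.

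Give the coordinates the weights $\alpha,\beta,\gamma$. Two quadratic monomials have
equal weight only if $\alpha+\gamma=2\beta$, and then that weight is $2$. Since $Q(e)=1$,
the part of $Q$ of lowest weight is therefore a single monomial $\widehat Q$ of weight
$0$. There are two possibilities:
\begin{itemize}
\item[(I)] $\beta=0$ and $\gamma=3-\alpha\ge4$, and $\widehat Q$ is the square of the middle
coordinate;
\item[(II)] the weights are $-k,k,3$ in some order, with $k\in\{1,2\}$ or $k\ge4$, and
$\widehat Q$ is the product of the coordinates of weights $\mp k$.
\end{itemize}

\begin{lemma}\label{orders}
The coefficients of $\om^n$ in $K$ and $t$ are $O(\th^{1-n})$ as $\th\to0$.
\end{lemma}

\begin{proof}
Call them $K_n$ and $t_n$. They are meromorphic on $\C$, since $P$ and its point of
contact $X(K)$ are meromorphic near $\C\times\{0\}$. The solutions of \eqref{ode} are
meromorphic, so $A_1=O(\th^{-2})$ and $A_0=O(\th^{-3})$ by Fuchs' criterion. Then
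$H=O(\th^{-2})$, and $\phi_n,\psi_n=O(\th^{1-n})$.

Substitute $(K,t)$ in \eqref{laz}, and compare the coefficients of $\om^{n+1}$. The
second equation expresses $t_n'$ through the $t_i$ with $i<n$, the $K_i$ with $i\le n-2$,
and their derivatives. The first expresses $K_n'$ through the $t_i$ with $i\le n+1$, the
$K_i$ with $i<n$, and their derivatives. Starting from $K_0=\th$ and $t_1=1/2$, induction
shows that both expressions are $O(\th^{-n})$. Integration gives the claim; no logarithm
occurs because the coefficients are meromorphic.
\end{proof}

Let $P^{(w)}$ be the component of $P$ of weight $w$. By Lemma \ref{orders} and
\eqref{xt}, $\th^{-w}P^{(w)}(\th,u\th)$ is a formal power series in $(\th,u)$. It is also
a meromorphic germ, hence it is holomorphic. So the limits
\[
\widehat P^{(w)}(\th,\om)=\lim_{\e\to0}\e^{-w}P^{(w)}(\e\th,\e\om)
\]
exist, and are homogeneous rational functions. Likewise $K(\e\th,\e)/\e$ has a formal
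limit $\xi(\th)=\th+O(1)$, a Laurent series in $1/\th$. Put
$\widehat P_j(\th)=\widehat P(\th+j,1)$ and $\xi_j(\th)=\xi(\th+j)$. Passing to the limit
in \eqref{refl}, we see that $\widehat P_j$ is reflected to $\widehat P_{j+1}$ at the
point $\xi_j$ of the curve $\hat e(\xi)=(\xi^\alpha,\xi^\beta,\xi^\gamma)$, with respect
to $\widehat Q$.

The coefficients of the plane spanned by $\widehat P_0,\widehat P_1$ are proportional to
non-zero multiples of $\xi^{-\alpha},\xi^{-\beta},\xi^{-\gamma}$. So the ratios of these
powers are rational functions of $\th$. Finally, since the weights add up to $3$,
\begin{equation}\label{jac}
\det(\widehat P,\widehat P_\th,\widehat P_\om)=c'(0)\,\om,\qquad c'(0)\neq0 .
\end{equation}

\subsection{Classification of the poles}

\begin{lemma}\label{poles}
At a pole, the weights are $(-1,1,3)$ and the point $X(0)$ is ordinary.
\end{lemma}

\begin{proof}
{\it Case} (I). Write $\widehat P_j=(z_j,1,w_j)$. The reflection law and the equation of
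the tangent line are
\[
z_0+z_1=2\xi^\alpha,\qquad \gamma z_0\,\xi^{-\alpha}-\alpha w_0\,\xi^{-\gamma}=\gamma-\alpha .
\]
The rational function $\xi^\alpha$ vanishes at infinity, so it has a finite pole, and
therefore so does $z_1$. Let $\th_0$ be a pole of $z_1$ with least real part. Then $z_0$
is regular at $\th_0$, so $\xi^\alpha$ has a pole there. The second equation gives
$w_0=O(\xi^\gamma)$ near $\th_0$.

Put $l=\gcd(\alpha,\gamma)$, which divides $3$. The function $\xi^l$ is rational and
vanishes at $\th_0$, and $\gamma/l\ge2$. So $w_0$ has a multiple zero at $\th_0$. By
homogeneity, $\widehat P$ is holomorphic at $(\th_0,1)$, and the differential of its last
component vanishes there. This contradicts \eqref{jac}.

\smallskip
{\it Case} (II). Write $\widehat P_j=(1/n_j,n_j,p_j)$ in the coordinates of weights
$-k,k,3$. Put $z_j=\xi_j^{3+k}$ and $w_j=\xi_j^{3-k}$; these are rational functions. A
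vector $(1/n,n,p)$ lies in the plane at $\xi_j$ if and only if
\[
2kp=(k-3)z_j/n+(k+3)w_jn .
\]
Since $\widehat P_{j+1}$ lies in two consecutive planes, this and \eqref{refl} give
\[
n_jn_{j+1}=\xi_j^{2k},\qquad
n_{j+1}^2=\frac{3-k}{3+k}\cdot\frac{z_{j+1}-z_j}{w_{j+1}-w_j}.
\]
Fix $\th_0\in\C$. Let $\mu_j$ be the order of $n_j$ at $\th_0$, and let $(3+k)\nu_j$ be
that of $z_j$. Both vanish for large $|j|$, and $\mu_j+\mu_{j+1}=2k\nu_j$. If
$\nu_j\ne\nu_{j+1}$, then also
\begin{equation}\label{val}
2\mu_{j+1}=\min_{i=j,j+1}(3+k)\nu_i-\min_{i=j,j+1}(3-k)\nu_i .
\end{equation}

Let $k\ge4$, and suppose that $\nu_{j+1}$ is the first non-zero term. Then
$\mu_{j+1}=0$. On the other hand, exactly one of the two minima in \eqref{val} is
non-zero, a contradiction. So $z_0$ has no zeros or poles in $\C$, which is incompatible
with $\xi\sim\th$.

Let $k\in\{1,2\}$. Then \eqref{val} reads $\mu_{j+1}=k\min(\nu_j,\nu_{j+1})$. Suppose
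that $\mu_j=0$ and $\nu_{j-1}\ge0$, as is the case for very negative $j$. Then
$\nu_j\ge0$. If $\nu_j=0$, then $\mu_{j+1}=0$. If $\nu_j>0$, then $\mu_{j+1}=2k\nu_j$,
which forces $\nu_{j+1}=\nu_j$ and $\mu_{j+2}=0$. By induction, $w_0=\xi^{3-k}$ is a
polynomial whose zeros come in pairs of distinct points of equal multiplicity. Its degree
is $3-k$. So $k=1$, and $\xi^2$ has two simple zeros.

The weights are therefore $(-1,1,3)$, and the vanishing sequence in the variable $\th$ is
$(0,2,4)$. So $X$ has local degree $1$ or $2$ at $0$, and in the second case $X(0)$ is
ordinary. Suppose that the local degree is $1$, and take a meromorphic function $\varphi$
on $\Sigma$ with a simple zero at $X(0)$. Then $\varphi(X(K(\th,\om)))$ is a meromorphic
germ. By Lemma \ref{orders}, its leading homogeneous part, evaluated at $\om=1$, is a
non-zero multiple of $\xi$. So $\xi$ is rational, although its square has simple zeros.
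This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conic}]
By Lemma \ref{poles}, all points of $X(\C)$ are ordinary. By Proposition
\ref{extension}, either $X$ is doubly periodic, and hence onto, or it is a rational
function of $\zeta$. In the latter case it omits at most the images of $\zeta=0$ and
$\zeta=\infty$.

At such an end, let $\alpha<\beta<\gamma$ be the leading exponents of $e$ in
$\zeta^{\pm1}$. The Wronskian with respect to $\th$ is constant, so
$\alpha+\beta+\gamma=0$. If $\beta\neq0$, the six quadratic monomials have distinct
non-zero weights, which contradicts $Q(e)=1$. So $\beta=0$, and the vanishing sequence of
the corresponding point of $\Sigma$ has the form $(0,k,2k)$.

In all cases, $\Sigma$ has two distinct points with sequences $(0,k_1,2k_1)$ and
$(0,k_2,2k_2)$, where $k_i\ge1$, and all its other points are ordinary. By
\eqref{plucker}, $\deg\cC+2g=k_1+k_2$. Since $\deg\cC\ge2\max(k_1,k_2)$, we get $g=0$,
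$k_1=k_2=k$ and $\deg\cC=2k$.

Place the two points at $u=0$ and $u=\infty$ in $\Sigma=\PP^1$. Linear forms restrict to
a three-dimensional space of polynomials of degree at most $2k$. The two tangent lines
give $u^{2k}$ and $1$, and a line through both points gives $u^k$. Hence $\cC$ is a
conic, contrary to our assumption.
\end{proof}

\section{Proof of the Main Theorem}\label{secproof}

Suppose that $\Gamma$ is not a conic, so that $d\ge3$. By Proposition \ref{newton} below,
$T$ has an integrable annulus under either hypothesis. By Proposition \ref{collar} it has
an integrable collar. This contradicts Proposition \ref{conic}. \qed

\appendix

\section{From rational integrability to action-angle coordinates}\label{app}

\begin{proposition}\label{newton}
A real-analytic exact area-preserving twist map which is rationally integrable on an
interval has an integrable annulus.
\end{proposition}

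The proof is a Newton scheme in which no frequency is excluded, because the resonant
numerators are quadratically small. A scheme of this kind is used at the boundary of a
Euclidean billiard in \cite{OA1,OA2}.

\begin{proof}
We recall three standard facts \cite{MF}. Non-contractible invariant curves are graphs.
Their orbits minimize the action, and so have no conjugate points. If such a curve
consists of periodic points, then by the twist condition it contains every periodic orbit
with the same rotation number.

Fix one of the given curves, of period $m$, and put $F=T^m$. In the absence of conjugate
points, the implicit function theorem shows that the curve is analytic, and that $F$
twists along it. The usual averaging gives, for every $L$, analytic coordinates $(\th,y)$
near the curve, in which the area form is a constant multiple of $d\th\wedge dy$ and
\[
F(\th,y)=(\th+\om(y),y)+O(y^L),\qquad \om(y)=y+O(y^2).
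\]
We write $F=\tau\circ\varphi\circ\tau$, with $\tau(\th,y)=(\th+\om(y)/2,y)$. Using $\om$ as
a coordinate in place of $y$, we define, for $r<\sigma\le1$,
\[
D(\sigma,r)=\{|\Im\th|+\tfrac12|\Im\om|<\sigma,\ |\om|<r\}.
\]

Suppose that $\varphi$ is real and exact symplectic, and that $|\varphi-{\rm id}|\le\e$ and
$|\om'-1|<1/2$ on $D(\sigma,r)$. Let $\delta<r/20$. The symbol $O_*$ denotes a bound up to
a fixed power of $N=\delta^{-1}\log(1/\e)$. We assume that $\e\le\delta^{C_0}$ for a
sufficiently large absolute constant $C_0$. On $D(\sigma-\delta,r-\delta)$, the map
$\varphi$ agrees up to $O_*(\e^2)$ with the time-one map of a real Hamiltonian
$f=\sum f_k(\om)e^{2\pi ik\th}=O_*(\e)$. Thus
\begin{equation}\label{fk}
|f_k(\om)|\le O_*(\e)\,e^{-2\pi|k|(\sigma-\delta)+\pi|k\,\Im\om|}.
\end{equation}

\smallskip
{\it Resonant coefficients.} Let $0<k\le N$, and let $\om_*=l/k$ with $l\in\Z$ and
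$|\om_*|<r-2\delta$. Write $F^k(\th,y)=(\th_k,y_k)$. For $|\Im\th|<\sigma-2\delta$, the
equation $\th_k=\th+l$ has a locally unique holomorphic solution $y=y(\th)$ with
$\om(y)=\om_*+O_*(\e)$. By exactness, $y_k=y$ at some real point of this graph. That point
is periodic, so it lies on a curve of periodic points. By local uniqueness and analytic
continuation, $y_k=y$ on the whole complex graph. Therefore
\[
\sum_{j=0}^{k-1}f_\th\big(\th+(j+\tfrac12)\om_*,\om_*\big)=O_*(\e^2),\qquad |\Im\th|<\sigma-2\delta .
\]
Taking the Fourier coefficients of index $\pm k$, we obtain
\begin{equation}\label{res}
|f_{\pm k}(l/k)|\le O_*(\e^2)\,e^{-2\pi k(\sigma-2\delta)}.
\end{equation}

\smallskip
{\it Division.} For $0<|k|\le N$, choose $r_k\in(r-4\delta,r-3\delta)$ so that
$|\sin\pi k\om|\ge c_0\delta\,e^{\pi|k\,\Im\om|}$ on the circle $|\om|=r_k$, with an absolute
constant $c_0>0$. Let $h_k$ be the Cauchy integral of $f_k/(2i\sin\pi k\om)$ over this
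circle. By \eqref{fk}, $|h_k|\le O_*(\e)e^{-2\pi|k|(\sigma-\delta)}$ for $|\om|<r-5\delta$.
By the residue theorem,
\[
f_k(\om)-2i\sin(\pi k\om)\,h_k(\om)=\sum_{|l/k|<r_k}f_k(l/k)\,\frac{\sin\pi(k\om-l)}{\pi(k\om-l)} .
\]
Each quotient on the right is bounded by $e^{\pi|k\,\Im\om|}$.

Put $h=\sum_{0<|k|\le N}h_ke^{2\pi ik\th}$, with $r_{-k}=r_k$ so that $h$ is real. Then
$h=O_*(\e)$ on $\{|\Im\th|<\sigma-5\delta,\ |\om|<r-5\delta\}$, and this set contains
$\tau^{\pm1}D(\sigma-5\delta,r-5\delta)$. Using \eqref{res} for $|k|\le N$, and \eqref{fk}
for $|k|>N$, we get
\[
f=f_0+h\circ\tau-h\circ\tau^{-1}+O_*(\e^2)\qquad\text{on } D(\sigma-5\delta,r-5\delta).
\]

\smallskip
{\it Iteration.} Let $G$ be the time-one map of $h$. Then
\[
G^{-1}FG=\tau\circ(\tau^{-1}G^{-1}\tau)\circ\varphi\circ(\tau G\tau^{-1})\circ\tau .
\]
The three middle factors compose to the time-one map of $f_0$, up to $O_*(\e^2)$. We absorb
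half of this shear into each factor $\tau$, which changes the function $\om(y)$ by
$O_*(\e)$. The new map has the same form as $F$ on $D(\sigma-10\delta,r-10\delta)$, with an
error $O_*(\e^2)\le\e^{3/2}$.

Choose $L>C_0$, then $r$ small, and iterate with $\delta_n=2^{-n}r/100$, $\e_0=O(r^L)$ and
$\e_{n+1}=\e_n^{3/2}$. The conditions $\e_n\le\delta_n^{C_0}$ and $|\om'-1|<1/2$ hold at
every step. The changes of coordinates converge on a fixed complex neighborhood of
$\T\times\{0\}$, and their limit conjugates $T^m$ to $(\th,\om)\mapsto(\th+\om,\om)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, {\it Geometry of algebraic curves, I}, Springer, 1985.
\bibitem{ADK} A. Avila, J. De Simoi and V. Kaloshin, An integrable deformation of an ellipse of small eccentricity is an ellipse, {\it Ann. of Math.} 184 (2016).
\bibitem{Bialy} M. Bialy, Convex billiards and a theorem by E. Hopf, {\it Math. Z.} 214 (1993).
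\bibitem{Bialy2} M. Bialy, Hopf rigidity for convex billiards on the hemisphere and hyperbolic plane, {\it Discrete Contin. Dyn. Syst.} 33 (2013).
\bibitem{BM1} M. Bialy and A. E. Mironov, Angular billiard and algebraic Birkhoff conjecture, {\it Adv. Math.} 313 (2017).
\bibitem{BM2} M. Bialy and A. E. Mironov, The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables, {\it Ann. of Math.} 196 (2022).
\bibitem{Bol} S. V. Bolotin, Integrable billiards on surfaces of constant curvature, {\it Math. Notes} 51 (1992).
\bibitem{BuMo} M. Burger and S. Mozes, Groups acting on trees: from local to global structure, {\it Publ. Math. IH\'ES} 92 (2000).
\bibitem{Gl} A. Glutsyuk, On polynomially integrable Birkhoff billiards on surfaces of constant curvature, {\it J. Eur. Math. Soc.} 23 (2021).
\bibitem{GS} A. Glutsyuk and E. Shustin, On polynomially integrable planar outer billiards and curves with symmetry property, {\it Math. Ann.} 372 (2018).
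\bibitem{Huang} G. Huang, Interior caustics and rigidity near noncircular ellipses, arXiv:2610.24848.
\bibitem{KS} V. Kaloshin and A. Sorrentino, On the local Birkhoff conjecture for convex billiards, {\it Ann. of Math.} 188 (2018), 315--380.
\bibitem{Koval} I. Koval, Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse, arXiv:2111.12171.
\bibitem{Levi} E. E. Levi, Studii sui punti singolari essenziali delle funzioni analitiche di due o pi\`u variabili complesse, {\it Ann. Mat. Pura Appl.} 17 (1910).
\bibitem{Mather} J. N. Mather, Differentiability of the minimal average action as a function of the rotation number, {\it Bol. Soc. Brasil. Mat.} 21 (1990).
\bibitem{MF} J. N. Mather and G. Forni, Action minimizing orbits in Hamiltonian systems, {\it Lecture Notes in Math.} 1589, Springer, 1994.
\bibitem{OA1} OpenAI, Rigidity of smooth billiards with a continuous caustic collar, preprint, 2026, github.com/openai/math.
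\bibitem{OA2} OpenAI, Continuous phase foliations create analytic caustic collars, preprint, 2026, github.com/openai/math.
\bibitem{Po} H. Poritsky, The billiard ball problem on a table with a convex boundary---an illustrative dynamical problem, {\it Ann. of Math.} 51 (1950).
\bibitem{Ran} T. Ransford, {\it Potential theory in the complex plane}, Cambridge Univ. Press, 1995.
\bibitem{Siu} Y.-T. Siu, {\it Techniques of extension of analytic objects}, Marcel Dekker, 1974.
\bibitem{Tab} S. Tabachnikov, {\it Geometry and billiards}, Amer. Math. Soc., 2005.
\bibitem{Tab2} S. Tabachnikov, On algebraically integrable outer billiards, {\it Pacific J. Math.} 235 (2008).
\bibitem{Tre} D. Treschev, Billiard map and rigid rotation, {\it Phys. D} 255 (2013).
\bibitem{Tutte} W. T. Tutte, A family of cubical graphs, {\it Proc. Cambridge Philos. Soc.} 43 (1947).
\end{thebibliography}

\end{document}
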